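\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cD}{\overline D}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}

\title{Capacity and the Bergman geometry of plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Bergman kernel and metric of every plane domain, up to absolute constants, in terms of logarithmic capacity. We also prove the sharp lower bound $\log(1/\delta)$ for the Bergman distance on bounded plane domains with H\"older Green function, and a conjecture of B.-Y.~Chen on the Bergman distance under a weak capacity density condition.
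\end{abstract}

\maketitle

\noindent\emph{Entre deux v\'erit\'es du domaine r\'eel, le chemin le plus facile et le plus court passe bien souvent par le domaine complexe (P.~Painlev\'e)}

\tableofcontents

\section{Introduction}

A plane domain carries three classical conformal metrics, those of Poincar\'e, Carath\'eodory and Bergman. Each is defined by an extremal problem for holomorphic maps, and one would like to read its size from the complement of the domain. Beardon and Pommerenke \cite{BP} did this for the Poincar\'e metric. For the Carath\'eodory metric it amounts to estimating analytic capacity, which was achieved by Tolsa \cite{To1}. Both results hold in all domains with absolute constants.

For the Bergman kernel and metric, it has been known since Carleson \cite{Ca} that the relevant quantity is logarithmic capacity. But in a general domain the known upper and lower bounds do not match. Our first purpose is to close this gap. The second is to remove the logarithmic losses in the known lower bounds for the Bergman distance.

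\medskip

The heuristic idea is electrical. Send the point of observation to $\infty$. The Bergman kernel then measures the energy needed to hold the complement at the voltage $\xi$, where $\xi$ is the coordinate. A Wiener sum measures such an energy when every scale is grounded. The two agree only if the ground is put at the right voltage, so one has to minimize over the functions $\xi-p$. For the Bergman metric one also has to minimize over monic quadratic polynomials.

\medskip

\textbf{New pointwise estimates.}

\medskip

Let $\Om\subset\CC$ be a domain with non-polar complement $E$, and let $A^2(\Om)$ be its space of square integrable holomorphic functions. For $j\ge0$ put
$$
K^{(j)}(z)=\sup\{|f^{(j)}(z)|^2 : f\in A^2(\Om),\ \|f\|\le1,\ f^{(i)}(z)=0\text{ for }i<j\}.
$$
Then $K=K^{(0)}$ is the Bergman kernel on the diagonal. The Bergman metric is $b(z)|dz|$, where $b^2=\partial\db\log K=K^{(1)}/K$, and $d_B$ denotes its distance.

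We define the \emph{Wiener moment} of a compact set $X\subset\CC$ by
$$
W(X)=\sum_{k\in\ZZ}\frac{4^k}{\log(2^{k+2}/\Capa X_k)},\qquad X_k=X\cap\{2^k\le|\xi|\le2^{k+1}\}.
$$
Here $\Capa$ is logarithmic capacity, and a polar $X_k$ contributes $0$. Put
$$
W_n(X)=\inf\{W(P(X)) : P\text{ a monic polynomial of degree }n\}.
$$
The complement seen from $z\in\Om$ is the compact set
$$
E_z=\{1/(w-z):w\in E\}\cup\{0\}.
$$

\begin{theorem}\label{main}
For every $n\ge1$ there is a constant $C_n$, depending only on $n$, such that for every $\Om$ and every $z\in\Om$,
$$
C_n^{-1}W_n(E_z)\le K^{(n-1)}(z)\le C_nW_n(E_z).
$$
In particular, with absolute constants,
$$
K(z)\asymp W_1(E_z),\qquad b(z)^2\asymp\frac{W_2(E_z)}{W_1(E_z)}.
$$
\end{theorem}

No regularity, boundedness or connectivity assumption is made. One consequence is the Bergman counterpart of Tolsa's theorem \cite{To2} on the bi-Lipschitz invariance of analytic capacity.

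\begin{corollary}\label{bilip}
If $\Phi:\CC\to\CC$ is $L$-bi-Lipschitz, then
$$
K^{(j)}_{\Phi(\Om)}(\Phi(z))\asymp K^{(j)}_\Om(z),
$$
with constants depending only on $L$ and $j$. In particular $\Phi:\Om\to\Phi(\Om)$ is bi-Lipschitz for the Bergman distances, with a constant depending only on $L$.
\end{corollary}

\medskip

\textbf{New distance estimates.}

\medskip

Now let $\Om$ be bounded and fix $z_0\in\Om$. Let $G>0$ be the Green function with pole $z_0$, and let $\delta(z)$ be the Euclidean distance from $z$ to $\partial\Om$.

\begin{theorem}\label{green}
For every $\eta>0$ there are $c,C>0$, depending on $\Om$, $z_0$ and $\eta$, such that
$$
G(z)\ge c\,\delta(z)^\eta\,e^{-Cd_B(z_0,z)},\qquad z\in\Om.
$$
Consequently, if $G=O(\delta^\alpha)$ near $\partial\Om$ for some $\alpha>0$, then there is $c'>0$ such that near $\partial\Om$
$$
d_B(z_0,z)\ge c'\,|\log\delta(z)|.
$$
\end{theorem}

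This is the order of growth in the disk. Under the same hypothesis, the line of work of Diederich--Ohsawa, B\l ocki and Chen gives $|\log\delta|/\log|\log\delta|$.

The last theorem concerns much thinner boundaries. Following Chen \cite{Ch3}, for $\eps>0$, $0<\lambda<1$, $\gamma>1$ and $a\in\partial\Om$ put
$$
N_a=\{k\ge1:\Capa(E\cap\cD(a,\lambda^k))\ge\eps\lambda^{\gamma k}\},
$$
and define the weak capacity density
$$
\mathcal D_W(\eps,\lambda,\gamma)=\liminf_{n\to\infty}\ \frac1{\log n}\ \inf_{a\in\partial\Om}\ \sum_{k\in N_a,\ k\le n}\frac1k .
$$
Chen proved that positive density gives the lower bound $\log\log|\log\delta|$ for the Bergman distance. He conjectured, at the end of the introduction of \cite{Ch3}, that one logarithm can be removed. We prove this conjecture.

\begin{theorem}\label{chen}
If $\mathcal D_W(\eps,\lambda,\gamma)>0$ for some $\eps,\lambda,\gamma$, then there is $c>0$ such that near $\partial\Om$
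$$
d_B(z_0,z)\ge c\,\log|\log\delta(z)|.
$$
This order of growth cannot be improved.
\end{theorem}

Section \ref{prelim} contains the background and the auxiliary lemmas. Earlier results are discussed in section \ref{history}, and the pointwise estimates are proved in section \ref{pointwise}. The lower bounds for the distance, in sections \ref{secgreen} and \ref{secchen}, do not depend on Theorem \ref{main}. We use that theorem again in section \ref{example} to prove the sharpness of Theorem \ref{chen}.

\section{Preliminaries.}\label{prelim}

We write $D(a,r)$ for the open disk, $\cD(a,r)$ for its closure, and $\|\cdot\|$ for the $L^2$ norm with respect to area. Unless we say otherwise, the constants in $\lesssim$ and $\asymp$ are absolute.

\subsection{Potential theory.}

We use the following classical facts, for which we refer to \cite{Ra}. A disk of radius $r$ has capacity $r$, and a segment of length $\ell$ has capacity $\ell/4$. A $1$-Lipschitz map does not increase capacity. A non-polar compact set $X$ has an equilibrium probability measure $\nu$, and
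$$
\iint\log|x-y|\,d\nu(x)\,d\nu(y)=\log\Capa X.
$$
By Frostman's theorem, $\int\log|\zeta-x|\,d\nu(x)\ge\log\Capa X$ for all $\zeta$, with equality on $X$ outside a polar set. If $X\cup Y$ has diameter at most $d$, then
\begin{equation}\label{subadd}
\frac1{\log(d/\Capa(X\cup Y))}\le\frac1{\log(d/\Capa X)}+\frac1{\log(d/\Capa Y)}.
\end{equation}
Finally, in the maximum principle for a subharmonic function bounded above on a bounded open set, a polar subset of the boundary can be ignored.

Splitting the integral at $|s-x|=2|x-y|$, we see that
\begin{equation}\label{two}
\int_{D(x,R)}\frac{dA(s)}{|s-x||s-y|}\lesssim1+\log^+\frac R{|x-y|}.
\end{equation}
Let $V_X(\zeta)=\int(\zeta-x)^{-1}d\nu(x)$, which is holomorphic off $X$. If $X\subset\cD(a,R)$, then \eqref{two} and Fubini's theorem give
\begin{equation}\label{cauchy}
\int_{D(a,2R)}|V_X|^2\,dA\lesssim\log\frac{2R}{\Capa X}.
\end{equation}

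\begin{lemma}\label{annular}
Suppose that $\Capa(E\cap\cD(a,r))\ge\eps r$, where $0<\eps\le1$, and let $0<\rho\le\eps^2r/2$. Then $X=E\cap\{\rho\le|\zeta-a|\le r\}$ has capacity at least $\rho$.
\end{lemma}

\begin{proof}
We have $\log(2r/\rho)\ge2\log(2/\eps)$. So \eqref{subadd}, with $d=2r$ and $Y=\cD(a,\rho)$, gives $\log(2r/\Capa X)\le2\log(2/\eps)$. This says that $\Capa X\ge\eps^2r/2$.
\end{proof}

The next lemma is a Harnack inequality across a set of small capacity. It is important that $c_0$ does not depend on $\theta$.

\begin{lemma}\label{harnack}
There is an absolute constant $c_0>0$ such that for each $\theta\in(0,1)$ there is $\eps\in(0,1)$ with the following property. Let $X\subset\cD(x,4s)$ be compact with $\Capa X\le4\eps s$. If $h\ge0$ is subharmonic in $D(x,4s)$ and harmonic off $X$, then
$$
\max_{\cD(x,\theta s)}h\ge c_0\max_{\cD(x,s)}h.
$$
\end{lemma}

\begin{proof}
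Assume $x=0$ and $s=1/4$. Enlarging $X$ if necessary, we may assume that it is not polar. Let $m$ be the maximum on the right. By the maximum principle, the compact set
$$
Y=\{h\ge m\}\cap\{1/4\le|\zeta|\le1/2\}
$$
meets every circle $|\zeta|=t$ with $1/4\le t\le1/2$. Hence $\Capa Y\ge1/16$. With $\mu$ and $\nu$ the equilibrium measures of $Y$ and $X$, put
$$
u(\zeta)=\frac14\int\log\left|\frac{1-\bar y\zeta}{\zeta-y}\right|d\mu(y),\qquad
v(\zeta)=\frac{\int\log(2/|\zeta-y|)\,d\nu(y)}{\log(2/\Capa X)}.
$$
By Frostman's theorem, $0\le u,v\le1$ in the unit disk $\DD$, and $v=1$ on $X$ outside a polar set. Since $v$ is lower semicontinuous, it is continuous wherever it equals $1$. The function $u$ tends to $0$ on $\partial\DD$, and $u\ge\frac14\log\frac54$ on $\cD(0,1/2)$.

The function $m(u-v)-h$ is harmonic and bounded above on $\DD\setminus(X\cup Y)$. Its upper limit is at most $0$ on $\partial\DD$, on $Y\setminus X$ (where $h$ is continuous), and on $X$ outside a polar set. Therefore $h\ge m(u-v)$ on $\DD\setminus(X\cup Y)$. The same inequality holds on $Y$, and almost everywhere on $X\cap\DD$.

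The mean of $v$ over $D(0,\theta/4)$ is at most $(1+\log(8/\theta))/\log(2/\eps)$. Averaging the inequality over this disk gives the lemma with $c_0=\frac18\log\frac54$, once $\eps$ is small.
\end{proof}

\subsection{The Wiener moment.}

The Wiener moment controls a weighted Dirichlet integral.

\begin{definition}\textbf{(Weighted capacity).}
For a compact set $F$ and a polynomial $P$, let
$$
\Gamma(P,F)=\inf\int_\CC|P|^2|\nabla\chi|^2\,dA.
$$
The infimum is over the real Lipschitz functions $\chi$ with compact support that equal $1$ near $F$.
\end{definition}

\begin{lemma}\label{cutoff}
If $P$ has degree $n\ge1$, then $\Gamma(P,F)\lesssim nW(P(F))$.
\end{lemma}

\begin{proof}
Let $X=P(F)$. Composing test functions with $P$ and changing variables gives $\Gamma(P,F)\le n\Gamma(\xi,X)$. It remains to bound $\Gamma(\xi,X)$.

Recall that the condenser capacity of a compact subset of a disk is $2\pi$ divided by its minimal Green energy (see for instance \cite[Section 2]{Ch3}). Put $r=2^{k+1}$. For $x,y\in\cD(0,r)$, the Green function of $D(0,4r)$ is at least $\log(2r/|x-y|)$. Thus there are Lipschitz functions $0\le\chi_k\le1$, supported in $D(0,4r)$ and equal to $1$ near $X_k$, such that
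$$
\int|\nabla\chi_k|^2\,dA\le\frac{2\pi}{\log(2^{k+2}/\Capa X_k)}
$$
up to an arbitrarily small error.

Fix $m\in\ZZ$. Let $\chi$ be the maximum of a standard cutoff function for $\cD(0,2^m)$ and of the finitely many $\chi_k$ with $k\ge m$ and $X_k\ne\emptyset$. Then $\chi=1$ near $X$, and $\int|\xi|^2|\nabla\chi|^2\lesssim4^m+W(X)$. Let $m\to-\infty$.
\end{proof}

\subsection{Bergman functions.}

For a non-empty compact set $F\subset\CC$ and $n\ge1$, let $\kappa_n(F)$ be the supremum of $|a|^2$ over all $\varphi\in A^2(\CC\setminus F)$ such that
\begin{equation}\label{expansion}
\|\varphi\|\le1,\qquad\varphi(\xi)=a\,\xi^{-n-1}+O(\xi^{-n-2})\quad(\xi\to\infty).
\end{equation}
The formula $\varphi(\xi)=\xi^{-2}f(z+1/\xi)$ defines an isometry from $A^2(\Om)$ onto $A^2(\CC\setminus E_z)$. Hence
\begin{equation}\label{invert}
K^{(n-1)}(z)=((n-1)!)^2\,\kappa_n(E_z).
\end{equation}
The following duality is of a kind that is classical in the theory of bounded point evaluations (compare \cite{He}).

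\begin{lemma}\label{dual}
We have $\pi^2\kappa_n(F)=\inf\|\db u\|^2$. The infimum is over the compactly supported Lipschitz functions $u$ that agree near $F$ with some monic polynomial of degree $n$. It does not change if $u$ is required to be smooth.
\end{lemma}

\begin{proof}
Let $\varphi\in A^2(\CC\setminus F)$, and let $u$ be a compactly supported Lipschitz function that agrees near $F$ with a polynomial $P$. Stokes' formula for $\varphi(P-u)$ gives, for large $R$,
\begin{equation}\label{stokes}
\frac1{2\pi i}\int_{|\xi|=R}\varphi P\,d\xi=-\frac1\pi\int\varphi\,\db u\,dA.
\end{equation}
If $P$ is monic of degree $n$ and \eqref{expansion} holds, the left side is $a$. So $\pi^2\kappa_n(F)\le\|\db u\|^2$.

Conversely, let $H\subset L^2(\CC\setminus F)$ be the space of all $\db u$, where $u\in C_c^\infty(\CC)$ agrees near $F$ with a polynomial of degree less than $n$. Fix $u_0\in C_c^\infty(\CC)$ equal to $\xi^n$ near $F$. The infimum over smooth functions is $d^2$, where $d$ is the distance from $\db u_0$ to $H$. There is $\varphi\in L^2(\CC\setminus F)$ with $\|\varphi\|\le1$, with $\int\varphi g=0$ for all $g\in H$, and with $|\int\varphi\,\db u_0|=d$.

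Taking the zero polynomial, Weyl's lemma shows that $\varphi$ is holomorphic off $F$. Being square integrable, it is $O(\xi^{-2})$ at infinity. Now \eqref{stokes}, with $P=1,\xi,\dots,\xi^n$, shows that \eqref{expansion} holds with $\pi|a|=d$.
\end{proof}

We shall use the Suita inequality, proved by B\l ocki \cite{Bl2}, and its extension by B\l ocki and Zwonek \cite[Theorem 3]{BZ}. In every plane domain,
\begin{equation}\label{suita}
K^{(j)}(z)\ge\frac{j!(j+1)!}{\pi}(\Capa E_z)^{2j+2}.
\end{equation}
We also need a form of Kobayashi's description \cite{Ko} of the Bergman metric.

\begin{lemma}\label{lipschitz}
For $f\in A^2(\Om)$ and $z,w\in\Om$,
$$
\left|\frac{|f(w)|}{\sqrt{K(w)}}-\frac{|f(z)|}{\sqrt{K(z)}}\right|\le\|f\|\,d_B(z,w).
$$
\end{lemma}

\begin{proof}
The orthogonal projection of $f$ onto the functions vanishing at $z$ is $f-f(z)K(\cdot,z)/K(z)$. Its derivative at $z$ is $f'(z)-f(z)\,\partial\log K(z)$, which is therefore at most $\|f\|\sqrt{K^{(1)}(z)}$ in modulus. Off the zeros of $f$ we get
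$$
\bigl|\nabla(|f|/\sqrt K)\bigr|=|f'-f\,\partial\log K|/\sqrt K\le\|f\|\,b.
$$
Integrate along curves.
\end{proof}

\subsection{Vitushkin's localization.}

Let
$$
\mathcal Cg(\zeta)=\frac1\pi\int\frac{g(s)}{\zeta-s}\,dA(s)
$$
be the Cauchy transform, so that $\db\mathcal Cg=g$. The next lemma is an $L^2$ estimate for Vitushkin's localization operator \cite{Vi}, with the usual correction of the first coefficient at infinity.

\begin{lemma}\label{local}
Let $a,r,\eps,\rho$ be as in Lemma \ref{annular}. Let $f$ be holomorphic in $\Om$, with $L^2$ norm at most $1$ on $\Om\cap D(a,2\rho)$. Denote by $\alpha$ its $L^2$ norm on $\Om\cap\{\rho<|\zeta-a|<2\rho\}$. Then there is $f_1\in A^2(\Om)$ such that:
\begin{enumerate}
\item[(i)] $\|f_1\|\lesssim1+\alpha\sqrt{\log(r/\rho)}$;
\item[(ii)] on $\Om\cap D(a,\rho/2)$, the difference $f_1-f$ is the restriction of a holomorphic function on $D(a,\rho/2)$ of modulus $\lesssim\alpha/\rho$;
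\item[(iii)] $|f_1(\zeta)|\lesssim\alpha r/|\zeta-a|^2$ for $\zeta\in\Om$ with $|\zeta-a|\ge2r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(D(a,2\rho))$ with $0\le\chi\le1$, $\chi=1$ on $D(a,\rho)$ and $|\nabla\chi|\lesssim1/\rho$. Put $g=f\db\chi$ on $\Om$ and $g=0$ on $E$. Then $\|g\|\lesssim\alpha/\rho$ and $\|g\|_{L^1}\lesssim\alpha$. With $X$ as in Lemma \ref{annular}, define
$$
f_1=\chi f-\mathcal Cg+mV_X,\qquad m=\frac1\pi\int g\,dA.
$$
This function is holomorphic in $\Om$. Both $X$ and the support of $g$ lie in $\{\rho\le|\zeta-a|\le r\}$, which gives (ii). For $s,x\in\cD(a,r)$ and $|\zeta-a|\ge2r$ we have
$$
\left|\frac1{\zeta-s}-\frac1{\zeta-x}\right|\le\frac{8r}{|\zeta-a|^2}.
$$
This gives (iii), and so the norm of $f_1$ outside $D(a,2r)$ is $\lesssim\alpha$.

By Young's inequality, the norm of $\mathcal Cg$ on $D(a,4\rho)$ is $\lesssim\rho\|g\|\lesssim\alpha$. Outside this disk $|\mathcal Cg|\lesssim\alpha/|\zeta-a|$. Hence the norm of $\mathcal Cg$ on $D(a,2r)$ is $\lesssim\alpha\sqrt{\log(r/\rho)}$. The same bound holds for $mV_X$, by \eqref{cauchy} and $\Capa X\ge\rho$. This proves (i).
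\end{proof}

\section{Capacity estimates for the Bergman functions.}

\subsection{Introduction.}\label{history}

Carleson \cite{Ca} proved that $A^2(\Om)$ is trivial exactly when $E$ is polar. Zwonek \cite{Zw} found a Wiener type criterion for $K$ to tend to infinity at a boundary point. Pflug and Zwonek \cite{PZ} estimated the functions $K^{(j)}$ of bounded domains by Wiener sums centered at $z$, with a logarithmic factor between the two bounds. B\l ocki and Zwonek \cite{BZ} complemented \eqref{suita} by
$$
K(z)\lesssim\frac1{\delta(z)^2\log\bigl(1/(\delta(z)\Capa E_z)\bigr)}.
$$
When $\partial\Om$ is uniformly perfect, Chen \cite{Ch1} proved that $K$ and $b$ are comparable to $\delta^{-2}$ and $\delta^{-1}$. Xiong and Zheng \cite{XZ}, \cite{Zh} studied weakly uniformly perfect domains, where these functions fluctuate widely. Theorem \ref{main} gives the exact order at each point of each domain.

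For the distance, Diederich and Ohsawa \cite{DO} obtained the lower bound $\log|\log\delta|$ on a class of domains in $\CC^n$ that includes the bounded pseudoconvex ones with $C^2$ boundary. They asked whether $|\log\delta|$ holds. B\l ocki \cite{Bl1} reached $|\log\delta|/\log|\log\delta|$, and Chen \cite{Ch2} extended this to all domains with positive hyperconvexity index. In the plane these are the domains with $G=O(\delta^\alpha)$ for some $\alpha>0$. See \cite{CX} for recent work on quantitative hyperconvexity.

The bound $|\log\delta|$ was known in the plane for uniformly perfect boundaries \cite{Ch1}, and under a strong capacity density condition which requires the same thick scales at all boundary points \cite{Ch3}. If the thick scales have positive density but depend on the point, the bound in \cite{Ch3} is B\l ocki's. In all these cases $G=O(\delta^\alpha)$, by a theorem of Carleson and Totik \cite{CT}, so Theorem \ref{green} applies. Our methods are one-dimensional and give nothing in $\CC^n$.

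\subsection{The pointwise estimates.}\label{pointwise}

Taking $u=\chi P$ in Lemma \ref{dual}, and then using Lemma \ref{cutoff}, we get
\begin{equation}\label{upper}
\kappa_n(F)\lesssim\inf_P\Gamma(P,F)\lesssim nW_n(F),
\end{equation}
where $P$ runs over the monic polynomials of degree $n$. The main point is the converse.

\begin{theorem}\label{converse}
Let $F$ be a non-empty compact set. Suppose that $u\in C_c^\infty(\CC)$ agrees near $F$ with a monic polynomial $P$ of degree $n$. Then there is a monic polynomial $Q$ of degree $n$ such that
$$
W(Q(F))\le C_n\|\db u\|^2.
$$
\end{theorem}

We choose $Q$ so that it is reproduced on $F$ by a weighted Cauchy integral of $g=\db u$. The weight is of the type introduced by Berndtsson and Andersson \cite{BA}. It depends on $Q$ itself, so $Q$ is found as a fixed point.

\begin{lemma}\label{fixed}
For every $\tau>0$ there is a monic polynomial $Q$ of degree $n$ such that
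\begin{equation}\label{repr}
Q(\xi)=\frac1\pi\int\frac{\tau^2+\overline{Q(s)}\,Q(\xi)}{\tau^2+|Q(s)|^2}\,\frac{g(s)}{\xi-s}\,dA(s),\qquad\xi\in F.
\end{equation}
\end{lemma}

\begin{proof}
Since $u=\mathcal Cg$, the right side of \eqref{repr} equals $u(\xi)+H_Q(\xi)$ for any $Q$, where
$$
H_Q(\xi)=\frac1\pi\int\frac{\overline{Q(s)}}{\tau^2+|Q(s)|^2}\,\frac{Q(\xi)-Q(s)}{\xi-s}\,g(s)\,dA(s).
$$
This is a polynomial of degree less than $n$ that depends continuously on $Q$. As $u=P$ on $F$, it suffices to solve $Q=P+H_Q$.

Let $N(\cdot)$ be the Euclidean norm of the coefficients. Then
$$
N(H_Q)\le C(g,n)\,N(Q)\int_{\operatorname{supp}g}\frac{|Q|}{\tau^2+|Q|^2}\,dA.
$$
The integral tends to $0$ when $N(Q)\to\infty$. Indeed, any such sequence has a subsequence along which $Q/N(Q)$ converges to a non-zero polynomial. Then $|Q|\to\infty$ almost everywhere, while the integrand is at most $1/(2\tau)$.

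So $N(H_Q)=o(N(Q))$. The map $Q\mapsto P+H_Q$ therefore sends a large closed ball of the affine space of monic polynomials into itself. Brouwer's theorem gives a fixed point.
\end{proof}

The weight makes the integral essentially local. For $Q(\xi)\ne0$, let $d(\xi)$ be the distance from $\xi$ to the zeros of $Q$, and put $B_\xi=D(\xi,d(\xi)/(4n))$. Factoring $Q$, we find
\begin{equation}\label{distort}
\left|\frac{Q(s)}{Q(\xi)}-1\right|\le\Bigl(1+\frac{|s-\xi|}{d(\xi)}\Bigr)^n-1\le\frac{2n|s-\xi|}{d(\xi)}\quad\text{if }|s-\xi|\le\frac{d(\xi)}n.
\end{equation}
In particular $\frac12|Q(\xi)|\le|Q|\le\frac32|Q(\xi)|$ on $B_\xi$.

\begin{lemma}\label{tail}
There is $\Lambda=\Lambda(n)$ such that, if $Q$ has degree $n$ and $|Q(\xi)|\ge\tau>0$, then
$$
\int_{\CC\setminus B_\xi}\frac{dA(s)}{|\xi-s|^2(\tau+|Q(s)|)^2}\le\frac{\Lambda^2}{\tau^2}.
$$
\end{lemma}

\begin{proof}
Write $d=d(\xi)$. For $R>0$ let $q(x)=Q(\xi+Rx)$ and $m=\max_{|x|\le2}|q|$. We claim that $m\ge\tau R/d$. This is clear if $R\le d$. If $R>d$, then $q$ has a zero of modulus $d/R<1$, and $|q'|\le m$ on the unit disk by Cauchy's estimate. So $\tau\le|q(0)|\le md/R$.

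Factor $q=m'\ell_1\cdots\ell_n$, where each $\ell_i$ has degree one and maximum modulus $1$ on $\cD(0,2)$. Then $|m'|\ge m$, and $\int_{D(0,2)}|\ell_i|^{-1}dA\lesssim1$. H\"older's inequality gives
$$
\int_{D(0,2)}|q|^{-1/n}\,dA\lesssim m^{-1/n}.
$$
Now $(\tau+|q|)^{-2}\le\tau^{-2}(\tau/|q|)^{1/n}$. So the annulus $R\le|s-\xi|\le2R$ contributes $\lesssim\tau^{-2}(d/R)^{1/n}$ to the integral. Sum over $R=2^id/(4n)$, $i\ge0$.
\end{proof}

\begin{proof}\textbf{(Theorem \ref{converse}).}
Note that $g\ne0$, since $u=\mathcal Cg$ is not zero. Put $\tau=2\Lambda\|g\|$ and take $Q$ from Lemma \ref{fixed}.

Let $\xi\in F$ with $|Q(\xi)|\ge\tau$. The weight in \eqref{repr} has modulus at most $2|Q(\xi)|/(\tau+|Q(s)|)$. Dividing by $|Q(\xi)|$, we get
$$
1\le\int\frac{|g(s)|}{|\xi-s|(\tau+|Q(s)|)}\,dA(s).
$$
By the Cauchy--Schwarz inequality and Lemma \ref{tail}, the part outside $B_\xi$ is at most $\Lambda\|g\|/\tau=1/2$. Since $|Q|\ge|Q(\xi)|/2$ on $B_\xi$, it follows that
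\begin{equation}\label{riesz}
|Q(\xi)|\le4\int_{B_\xi}\frac{|g(s)|}{|\xi-s|}\,dA(s).
\end{equation}

Put $X=Q(F)$. Fix $k$ such that $2^k\ge\tau$ and $X_k$ is not polar. The map $Q$ sends the compact set $F\cap Q^{-1}(X_k)$ onto $X_k$. So there is a probability measure $\sigma$ on this set whose image under $Q$ is the equilibrium measure of $X_k$. The function
$$
U(s)=\int\frac{\mathbf 1_{B_\xi}(s)}{|\xi-s|}\,d\sigma(\xi)
$$
vanishes outside $S_k=\{2^{k-1}\le|Q|\le2^{k+2}\}$. Integrating \eqref{riesz} against $\sigma$ gives
\begin{equation}\label{pair}
2^k\le4\,\|g\|_{L^2(S_k)}\|U\|.
\end{equation}

We have $\|U\|^2=\iint J\,d\sigma\,d\sigma$, where
$$
J(\xi,\xi')=\int_{B_\xi\cap B_{\xi'}}\frac{dA(s)}{|\xi-s||\xi'-s|}.
$$
Suppose that the two disks meet and, by symmetry, that $d(\xi)\ge d(\xi')$. Then $|\xi-\xi'|\le d(\xi)/(2n)$, and \eqref{distort} gives
$$
\frac{d(\xi)}{4n|\xi-\xi'|}\le\frac{2^k}{|Q(\xi)-Q(\xi')|}.
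$$
Since $|Q(\xi)-Q(\xi')|\le2^{k+2}$, we obtain from \eqref{two}
$$
J(\xi,\xi')\lesssim\log\frac{2^{k+3}}{|Q(\xi)-Q(\xi')|}.
$$
This also holds when the disks are disjoint, because the right side is positive. Using $\Capa X_k\le2^{k+1}$, we conclude that
$$
\|U\|^2\lesssim\log\frac{2^{k+3}}{\Capa X_k}\le2\log\frac{2^{k+2}}{\Capa X_k}.
$$

By \eqref{pair}, the $k$-th term of $W(X)$ is $\lesssim\int_{S_k}|g|^2$. Each point lies in at most four of the sets $S_k$, so these terms have sum $\lesssim\|g\|^2$. Every term is at most $4^k/\log2$, so the terms with $2^k<\tau$ have sum $\lesssim\tau^2=4\Lambda^2\|g\|^2$.
\end{proof}

\begin{proof}\textbf{(Theorem \ref{main}).}
Lemma \ref{dual} and Theorem \ref{converse} give $W_n(F)\le\pi^2C_n\kappa_n(F)$. Hence the three quantities in \eqref{upper} are comparable, with constants depending only on $n$. Apply this to $F=E_z$ and use \eqref{invert}.
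\end{proof}

\begin{proof}\textbf{(Corollary \ref{bilip}).}
Define $\Psi(0)=0$ and
$$
\Psi(\xi)=\frac1{\Phi(z+1/\xi)-\Phi(z)}.
$$
The identity $|1/x-1/y|=|x-y|/|xy|$ shows that $\Psi$ is an $L^3$-bi-Lipschitz homeomorphism of $\CC$. It maps $E_z$ onto $(\Phi(E))_{\Phi(z)}$.

To $P=\prod_{i=1}^n(\xi-p_i)$ associate $\tilde P=\prod_{i=1}^n(\xi-\Psi(p_i))$. Then $|\tilde P\circ\Psi|\le L^{3n}|P|$. Composing test functions with $\Psi^{-1}$ gives
$$
\Gamma(\tilde P,\Psi(E_z))\le C(L,n)\,\Gamma(P,E_z).
$$
We have just seen that $K^{(n-1)}(z)$ is comparable to $\inf_P\Gamma(P,E_z)$. This proves one inequality, and the other follows by using $\Phi^{-1}$. The last assertion follows from $b^2=K^{(1)}/K$.
\end{proof}

\subsection{The Bergman distance and the Green function.}\label{secgreen}

We first show that one thick disk bounds the metric from below, whatever the complement looks like at smaller scales.

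\begin{proposition}\label{thick}
If $z\in\Om$ and $\Capa(E\cap\cD(z,r))\ge\eps r$, then $b(z)\ge c(\eps)/r$, where $c(\eps)>0$ depends only on $\eps$.
\end{proposition}

\begin{proof}
Assume $z=0$ and $r=1$, and put $\rho=\eps^2/2$. In this proof $c$ and $C$ depend only on $\eps$.

Let $X$ be given by Lemma \ref{annular}, and let $\Om'$ be the component of $\CC\setminus X$ containing $0$. It contains both $\Om$ and $D(0,\rho)$. Inversion does not decrease distances in the closed unit disk, so the inverted image of $X$ has capacity at least $\rho$. We apply \eqref{suita} to $\Om'$ twice. With $j=1$ it gives $K^{(1)}_\Om(0)\ge K^{(1)}_{\Om'}(0)\ge c$. With $j=0$ it gives $h\in A^2(\Om')$ such that $h(0)=1$ and $\|h\|\le C$. Cauchy's estimate in $D(0,\rho)$ then gives $|h'(0)|\le C$.

Choose $f\in A^2(\Om)$ with $\|f\|=1$ and $f(0)=\sqrt{K(0)}$. Lemma \ref{local}, applied to $\zeta f(\zeta)$, provides $f_1\in A^2(\Om)$ with
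$$
\|f_1\|+|f_1(0)|+\bigl|f_1'(0)-\sqrt{K(0)}\bigr|\le C.
$$
The function $f_1-f_1(0)h$ vanishes at $0$ and has norm at most $C$. Therefore
$$
\sqrt{K(0)}\le C+C\sqrt{K^{(1)}(0)}.
$$
Since $K^{(1)}(0)\ge c$, this gives $b(0)\ge c$.
\end{proof}

The function $\log G$ need not be Lipschitz for the Bergman distance. We replace $G$ by a minimum over scales, whose logarithm is.

\begin{proof}\textbf{(Theorem \ref{green}).}
Let $\omega$ be the harmonic measure of $\Om$ at $z_0$. The formula
$$
G(\zeta)=\int\log|\zeta-s|\,d\omega(s)-\log|\zeta-z_0|
$$
extends $G$ to a non-negative subharmonic function on $\CC\setminus\{z_0\}$. Put $R=\delta(z_0)/8$ and $D_0=D(z_0,4R)$. For $x\in\Om\setminus D_0$ define
$$
S(x,r)=\max_{\cD(x,r)}G,\qquad H(x)=\min_{0<r\le R}r^{-\eta}S(x,r).
$$
The function $S(x,\cdot)$ is continuous and at least $G(x)>0$. So the minimum is positive and is attained at some radius $r(x)$. We claim that
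\begin{equation}\label{claim}
1/r(x)\le C_1b(x),
\end{equation}
with $C_1$ independent of $x$.

Choose $\theta\in(0,1)$ with $\theta^\eta<c_0$, and let $\eps$ be given by Lemma \ref{harnack}. Suppose first that $s=r(x)/\theta\le R$. By minimality,
$$
S(x,\theta s)\le\theta^\eta S(x,s)<c_0S(x,s).
$$
Since $z_0\notin D(x,4s)$, Lemma \ref{harnack} forces $\Capa(E\cap\cD(x,4s))>4\eps s$. Proposition \ref{thick} now gives \eqref{claim}. In the remaining case $r(x)>\theta R$, and \eqref{claim} follows from $b\ge1/\diam\Om$. To see this last inequality at $x$, multiply an extremal function for $K(x)$ by $\zeta-x$.

Let $x,y\in\Om\setminus D_0$ with $t=|x-y|\le1/(2C_1b(x))$. Then $t\le r(x)/2$, and $\cD(y,r(x)-t)\subset\cD(x,r(x))$. Hence
\begin{equation}\label{step}
\log H(y)-\log H(x)\le-\eta\log\Bigl(1-\frac t{r(x)}\Bigr)\le2\eta C_1\,b(x)\,|x-y|.
\end{equation}

Now let $\delta(z)\le R$, and take any piecewise smooth curve in $\Om$ from $z$ to $z_0$. Follow it until it first meets $\partial D_0$, and sum \eqref{step} over finer and finer subdivisions. On $\partial D_0$ we have $H\ge R^{-\eta}\min_{\partial D_0}G>0$. Taking the infimum over curves, we obtain
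$$
H(z)\ge c\,e^{-2\eta C_1d_B(z_0,z)}.
$$
On the other hand, Harnack's inequality in $D(z,\delta(z))$ gives
$$
H(z)\le(\delta(z)/2)^{-\eta}S(z,\delta(z)/2)\le3\,(\delta(z)/2)^{-\eta}G(z).
$$
This proves the first assertion when $\delta(z)\le R$. On the compact set $\{\delta\ge R\}$ the function $G$ is bounded below, so the assertion holds there too. For the second assertion take $\eta=\alpha/2$.
\end{proof}

\subsection{Chen's conjecture.}\label{secchen}

The disks provided by the hypothesis of Theorem \ref{chen} are not uniformly thick, so Proposition \ref{thick} is not enough. We show that passing one such disk still costs a definite Bergman length.

\begin{definition}\textbf{(Admissible radii).}
Fix $\beta>1$. A radius $r$ is admissible at $a\in\partial\Om$ if $\Capa(E\cap\cD(a,r))\ge r^\beta$.
\end{definition}

\begin{proposition}\label{cross}
Let $\Om$ be bounded and $p=4\beta+3$. There are $M\ge2$ and $c,r_0>0$, depending only on $\beta$ and $\diam\Om$, with the following property. Let $r\le r_0$ and $r'\le r^p$ be admissible at $a\in\partial\Om$. If $z,w\in\Om$ satisfy $|z-a|=Mr$ and $|w-a|=Mr'$, then
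$$
d_B(z,w)\ge c.
$$
\end{proposition}

\begin{proof}
In this proof the implicit constants may depend on $\beta$. We choose first $M$ large and then $r_0$ small.

Let $t\le r_0$ be admissible and $X=E\cap\cD(a,t)$. By \eqref{cauchy} with $R=\diam\Om$, we have $\int_\Om|V_X|^2\lesssim\log(1/t)$. For $|\zeta-a|\ge2t$, the real part of $(\zeta-a)V_X(\zeta)$ is at least $1/2$. Therefore
\begin{equation}\label{klower}
K(\zeta)\gtrsim\frac1{|\zeta-a|^2\log(1/t)},\qquad\zeta\in\Om,\ |\zeta-a|\ge2t.
\end{equation}

Choose $f\in A^2(\Om)$ with $\|f\|=1$ and $f(w)=\sqrt{K(w)}$. Let $N=\lfloor\log_2(1/r)\rfloor$. The annuli $\{\rho<|\zeta-a|<2\rho\}$, with $\rho=2^{-i}r^{2\beta}$ and $1\le i\le N$, are disjoint. So on one of them the norm $\alpha$ of $f$ satisfies
$$
\alpha^2\le\frac1N\lesssim\frac1{\log(1/r)}.
$$
For this annulus $r^{2\beta+1}\le\rho\le r^{2\beta}\le r^{2\beta-1}/2$. We may thus apply Lemma \ref{local} with $\eps=r^{\beta-1}$. The smallness of $\alpha$ cancels the logarithm in (i), and $\|f_1\|\lesssim1$.

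By (iii), and by \eqref{klower} with $t=r$,
$$
\frac{|f_1(z)|}{\sqrt{K(z)}}\lesssim\frac{\alpha\sqrt{\log(1/r)}}M\lesssim\frac1M.
$$
Fix $M$ so that the left side is at most $1/4$.

If $r_0$ is small, then $Mr'<\rho/2$, and \eqref{klower} with $t=r'$ gives $K(w)\ge1/r'$. By (ii),
$$
\frac{|f_1(w)-f(w)|}{\sqrt{K(w)}}\lesssim\frac{\sqrt{r'}}\rho\le r^{p/2-2\beta-1}=\sqrt r.
$$
So $|f_1(w)|/\sqrt{K(w)}\ge3/4$ for small $r_0$. Lemma \ref{lipschitz} gives $\|f_1\|\,d_B(z,w)\ge1/2$.
\end{proof}

\begin{proof}\textbf{(Theorem \ref{chen}, lower bound).}
Apply Proposition \ref{cross} with $\beta=\gamma+1$. Fix $k_0$ with
$$
\lambda^{k_0}<\min\{\eps,\ r_0,\ \delta(z_0)/M\}.
$$
If $k\in N_a$ and $k\ge k_0$, then $\lambda^k$ is admissible at $a$. By hypothesis there is $c_1>0$ such that, for all large $n$ and all $a\in\partial\Om$,
\begin{equation}\label{density}
\sum_{k\in N_a,\ k_0\le k\le n}\frac1k\ge c_1\log n.
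\end{equation}

Let $z$ be close to $\partial\Om$, and let $a$ be a nearest boundary point. Let $n$ be the largest integer with $M\lambda^n>\delta(z)$. Let $k_1$ be the least element of $N_a\cap[k_0,n]$. As long as possible, let $k_{j+1}$ be the least element of $N_a\cap[pk_j,n]$. This produces $k_1<\dots<k_J$.

The intervals $[k_j,pk_j)$ cover $N_a\cap[k_0,n]$, and each contributes at most $1+\log p$ to \eqref{density}. Hence
$$
J\ge\frac{c_1\log n}{1+\log p}.
$$
Every curve in $\Om$ from $z_0$ to $z$ meets the circles $|\zeta-a|=M\lambda^{k_j}$, and the first meetings occur in the order $j=1,\dots,J$. Since $\lambda^{k_{j+1}}\le(\lambda^{k_j})^p$, Proposition \ref{cross} shows that the curve has Bergman length at least $c(J-1)$. Finally $\log n\sim\log|\log\delta(z)|$ as $\delta(z)\to0$.
\end{proof}

\subsection{An example.}\label{example}

It remains to prove that Theorem \ref{chen} is sharp. We use a Zalcman type domain; the Bergman distance on domains of this kind is also studied in \cite{XZ} and \cite{Zh}. The computation shows how the best polynomial in Theorem \ref{main} changes with the point.

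Let $r_1=1/16$, $r_{j+1}=r_j^2$, and
$$
\Om=\DD\setminus\Bigl(\{0\}\cup\bigcup_{j\ge1}\cD(r_j,r_j/2)\Bigr).
$$
For small $t$, the disk $\cD(0,t)$ contains a removed disk of radius $\gtrsim t^2$. If $a\in\partial\Om$ and $t\ge2|a|$, then $\cD(a,t)\supset\cD(0,t/2)$. If $t<2|a|$, then $E\cap\cD(a,t)$ contains a disk of radius $\gtrsim t$. So $\Capa(E\cap\cD(a,t))\gtrsim t^2$ at all boundary points, and $\mathcal D_W(\eps,1/2,2)=1$ for small $\eps$.

Fix a large $j$, and put $R=r_j$, $r=R^2$ and $L=\log(1/R)$. Let $z=-x$ with $r\le x\le R$. The test functions $R/(\zeta-R)^2$, $r/(\zeta-r)^2$ and $1/(\zeta-r)$ give
$$
K(z)\gtrsim\frac1{R^2}+\frac{r^2}{x^4}+\frac1{Lx^2}.
$$
We also have
$$
E_z\subset\cD(0,2/R)\cup\cD(1/x,2r/x^2).
$$
Directly from the definition, $W(X)\lesssim s^2$ if $X\subset\cD(0,s)$. Likewise
$$
W(X)\lesssim s^2+\frac{|q|^2}{\log(|q|/t)}\quad\text{if }X\subset\cD(0,s)\cup\cD(q,t),\ \ t\le|q|/2.
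$$
Theorem \ref{main} with $n=2$ now gives the following upper bounds, up to absolute constants:
$$
\renewcommand{\arraystretch}{2.2}
\begin{array}{c|c|c|c}
\text{range of }x&P(\xi)&K^{(1)}(z)&b(z)\\ \hline
{[R/\sqrt L,\ R]}&\xi^2&\dfrac1{R^4}+\dfrac1{Lx^4}&\dfrac1R+\dfrac R{\sqrt L\,x^2}\\
{[r\sqrt L,\ R/\sqrt L]}&\xi(\xi-1/x)&\dfrac1{R^2x^2}+\dfrac{r^2}{x^6}&\dfrac{\sqrt L}R+\dfrac{r\sqrt L}{x^2}\\
{[r,\ r\sqrt L]}&(\xi-1/x)^2&\dfrac{r^4}{x^8}+\dfrac1{Lx^4}&\dfrac r{x^2}+\dfrac1{r\sqrt L}
\end{array}
$$
In each row, the integral of the last entry over the given range is bounded independently of $j$. Thus $d_B(-r_j,-r_{j+1})\lesssim1$. Since $\delta(-r_j)=r_j$, we get
$$
d_B(-r_1,-r_j)\lesssim j\asymp\log|\log\delta(-r_j)|.
$$
This completes the proof of Theorem \ref{chen}. \qed

\end{document}
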